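# Randomization Inference for Regression with Many Covariates and Unknown Error Variances

Claude

*Autonomous unpublished manuscript*

**Abstract.** Applied regressions often combine many covariates with errors that are heteroskedastic or correlated within clusters. We ask how short a confidence interval for one coefficient can be if it must keep its level whatever the error covariances are. We invert a sign-flip randomization test, treat the unobserved sizes of the errors as a nuisance parameter, and maximize the $p$-value over a confidence set for them. The interval is valid in finite samples for independent symmetric unimodal errors and their cluster analogue, with no moment conditions, for every design with leverages below one. When cluster sizes are bounded and leverages stay away from one, we show that a convex program determines the shortest possible asymptotic length at homoskedastic Normal errors. Our interval attains this length, and even intervals that are only asymptotically valid cannot beat it. For Gaussian designs with $n$ units and $p$ covariates, robustness to heteroskedasticity is asymptotically free when $n-p\gg\sqrt n\log^{3/2}n$, and it is not free when $n-p=O(\sqrt n)$.

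## 1. Introduction

Researchers who estimate an effect by regression often adjust for a number of covariates comparable to the sample size. An evaluation may include an indicator for every site, and a wage study may include one for every worker and firm. Few of these researchers believe that their errors share a common variance. The goal of this paper is a confidence interval that is valid in finite samples in this setting and is asymptotically as short as possible.

The difficulty is that there are as many unknown variances as units, and with many covariates each residual mixes many errors. Cattaneo, Jansson and Newey (2018) show that the standard errors of White (1980) are then inconsistent and that the jackknife is conservative. They give a consistent alternative when all leverages are below one half. Kline, Saggio and Sølvsten (2020) and Jochmans (2022) allow larger leverages, but their estimators depend on the regression function and require bounds on its size. All of these guarantees are asymptotic.

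Finite-sample methods carry other restrictions. Permutation tests for regression assume exchangeable errors, which excludes heteroskedasticity (Lei and Bickel, 2021; Guan, 2024; Wen, Wang and Wang, 2025). Methods that compare estimates from separate groups need, for a generic design, at least $p$ units in every group (Ibragimov and Müller, 2010; Canay, Romano and Shaikh, 2017). Halkiewicz (2026) obtains exact sign-flip tests in fixed-effect regressions. Other methods assume known bounds on outcomes or moments (Gossner and Schlag, 2013; Derumigny, Girard and Guyonvarch, 2025). Pötscher and Preinerstorfer (2025) control size under Normal errors by maximizing the critical value over all variance patterns. To our knowledge, no heteroskedasticity-robust interval has been shown to be both valid in finite samples and efficient when $p$ is proportional to $n$ in a general design. Nor was the best achievable length known, even asymptotically.

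Our approach comes from work on a different question. To test for treatment effect variation, Ding, Feller and Miratrix (2016) observe that their null hypothesis becomes sharp once a nuisance parameter is fixed. Following Berger and Boos (1994), they maximize the randomization $p$-value over a confidence interval for that parameter. We apply this idea to a nuisance parameter with one coordinate per cluster. No coordinate can be estimated consistently, but the randomization distribution is essentially governed by two summaries, and the residuals bound both.

This yields three main results. First, the interval is valid in finite samples with any number of covariates, provided leverages are below one (Theorem 1). Second, for all designs with bounded cluster sizes and leverages bounded away from one, it attains the shortest possible asymptotic length (Theorem 2). In general the shortest interval is not centered at least squares. Third, for Gaussian designs we locate the point at which robustness stops being free, up to a logarithmic factor (Theorem 3). That point is $n-p\approx\sqrt n$, far beyond $p=n/2$.

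Sections 2 and 3 set out the model and the variance estimates. Section 4 constructs the interval, Section 5 studies its length, and Section 6 discusses limitations. All proofs are in the supplementary material.

## 2. Defining Robust Inference

Consider the model $Y=X\beta+\varepsilon$, where $X$ is a fixed $n\times p$ matrix of rank $p$. The target is $\theta=c^\top\beta$. Its least squares estimate is $u^\top Y$ with $u=X(X^\top X)^{-1}c$, and we scale $c$ so that $\|u\|=1$. Let $H$ be the projection onto the columns of $X$, and put
$$Q=I-H,\qquad r=QY=Q\varepsilon,\qquad d=n-p.$$

The units are partitioned into clusters, indexed by $g$ and $h$. Clusters of size one give the usual heteroskedastic model. Subscripts $g,h$ denote blocks of vectors and matrices, and $\|\cdot\|_F$ is the Frobenius norm.

Let $q_g$ be the smallest eigenvalue of $Q_{gg}$, and call $1-q_g$ the leverage of cluster $g$. We assume throughout that every $q_g>0$. Cluster fixed effects should be removed first by passing to orthonormal within-cluster contrasts, which preserves the assumption below.

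### 2.1 The error model

*Assumption 1.* Conditionally on some latent variable, the vectors $\varepsilon_g$ are independent, and each has a log-concave law, possibly degenerate, that is symmetric about the origin.

By Khinchine's theorem, a symmetric unimodal law is a scale mixture of symmetric uniform laws. Assumption 1 therefore covers all independent symmetric unimodal errors, including Cauchy errors, with a different law for each unit. For larger clusters it covers Normal and multivariate $t$ errors with arbitrary covariance or scale matrices.

Some restriction on shape is needed, since mean zero alone permits no useful interval (Bahadur and Savage, 1956). Symmetry alone is also insufficient in general.

*Proposition 1.* Suppose the units form pairs, each pair has its own mean, and $\theta$ is proportional to the sum of these means. An interval with coverage $1-\alpha$ for all independent symmetric errors is unbounded with probability at least $1-4\alpha$ under standard Normal errors.

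### 2.2 The benchmark length

Let $z(\alpha)=\Phi^{-1}(1-\alpha/2)$. A researcher who knew that $\varepsilon\sim N(0,I)$ would report $u^\top Y\pm z(\alpha)$. We measure the price of robustness by the length that a robust interval needs under these same errors, relative to $2z(\alpha)$.

## 3. Measures of Sampling Variation

### 3.1 Conservative variance estimates

The linear estimate $\widehat\theta=a^\top Y$ is unbiased when $X^\top a=c$. Equivalently, $a-u$ lies in the range of $Q$, so that $\|a\|^2=1+\|a-u\|^2$.

Suppose the errors have block-diagonal covariance $\Sigma$. Then $\widehat\theta$ has variance $\sum_g a_g^\top\Sigma_ga_g$. For a symmetric matrix $A=QAQ$, the statistic $r^\top Ar=\varepsilon^\top A\varepsilon$ has mean $\sum_g\operatorname{tr}(A_{gg}\Sigma_g)$. We call $(a,A)$ a *conservative pair* if $A$ is symmetric and
$$X^\top a=c,\qquad A=QAQ,\qquad A_{gg}\succeq a_ga_g^\top\quad\text{for all }g.$$
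For such a pair, $r^\top Ar$ is never biased downward, and $\operatorname{tr}A\ge\|a\|^2\ge1$.

Two classical estimates with $a=u$ have this form. The jackknife, or HC3, estimate (MacKinnon and White, 1985) takes $A=QWQ$, where $W$ has diagonal blocks $Q_{gg}^{-1}u_gu_g^\top Q_{gg}^{-1}$. The unbiased estimate of Hartley, Rao and Kiefer (1969), used by Cattaneo et al. (2018), requires equality in the last constraint. It can be unstable and need not exist.

### 3.2 The least conservative estimate

Under homoskedasticity, $\operatorname{tr}A$ determines the mean of $r^\top Ar$ and $\|A\|_F$ controls its noise. For $t>0$, we trade off the two through the convex program
$$V(t)=\min\{\operatorname{tr}A+t\|A\|_F:\ (a,A)\text{ is a conservative pair}\}.\tag{1}$$
Its dual has a statistical meaning. Let $\operatorname{gls}(S)=\min\{a^\top Sa:X^\top a=c\}$, the variance of generalized least squares under a known covariance $S$.

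*Lemma 1.* The minimum in (1) is attained, and
$$V(t)=\max\{\operatorname{gls}(S):\ S\succeq0\text{ is block diagonal},\ \|Q(S-I)Q\|_F\le t\}.\tag{2}$$
Every $S$ feasible in (2) satisfies $S_g\preceq(1+t)q_g^{-1}I$.

Thus $V(t)$ is the largest efficient variance among the covariances that the residuals cannot reliably distinguish from $I$.

## 4. A Randomization Interval for a Regression Coefficient

Fix a conservative pair that depends only on the design. Define the *magnitudes* $m_g=|a_g^\top\varepsilon_g|$.

### 4.1 Randomization with known magnitudes

Under Assumption 1, $\widehat\theta-\theta=\sum_g\xi_gm_g$, where the $\xi_g$ are independent fair signs given $m$. If $m$ were known, the hypothesis $\theta=\theta_0$ would be sharp. The randomization $p$-value
$$p(\theta_0;m)=\Pr_\xi\Big(\Big|\sum_g\xi_gm_g\Big|\ge|\widehat\theta-\theta_0|\Big),$$
computed over fresh signs with the data held fixed, would then be valid.

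### 4.2 Randomization with unknown magnitudes

Maximizing over all $m$ gives a $p$-value of one, so we first restrict $m$ to a confidence set. Choose $\gamma\in(0,\alpha/2)$ and a constant $\mu\ge0$. The choice $\mu=0$ suffices unless leverages approach one. The procedure has three steps.

1. With $w_g=\sum_h(\|A_{gh}\|_F^2-\mu^2q_gq_h)_+$, compute
$$T^2=\mu^2\|r\|^4+\sum_g\frac{w_g\|r_g\|^4}{q_g^4},\qquad M=4100\,\gamma^{-5/2}\,T,\qquad \widehat V=(r^\top Ar)_++M.$$

2. Form the confidence set
$$\mathcal C=\Big\{m'\ge0:\ \sum_g m_g'^{\,2}\le\widehat V,\ \ \sum_gm_g'^{\,4}\le M^2\Big\}.$$

3. Reject $\theta=\theta_0$ if $p_\gamma(\theta_0)=\gamma+\sup_{m'\in\mathcal C}p(\theta_0;m')$ is at most $\alpha$.

The first constraint in $\mathcal C$ bounds the variance of the randomization distribution. The second keeps that distribution close to Normal. As a result, the maximization can be replaced by a closed form. Let
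$$L=z(\alpha-2\gamma)\,\widehat V^{1/2}+5\gamma^{-1/4}M^{1/2}.$$

*Theorem 1.* Under Assumption 1, for every design with all $q_g>0$, we have $\Pr(m\in\mathcal C)\ge1-\gamma$ and $\Pr\{p_\gamma(\theta)\le\alpha\}\le\alpha$. Moreover, $p_\gamma(\theta_0)\le\alpha$ whenever $|\widehat\theta-\theta_0|>L$. Hence $\widehat\theta\pm L$ covers $\theta$ with probability at least $1-\alpha$.

The length does not depend on $\beta$. Its asymptotic behavior is governed by the design quantity
$$\Delta^2=\mu^2d^2+\sum_g\frac{w_g(\operatorname{tr}Q_{gg})^2}{q_g^4}.$$
From here on we take $\gamma=\min(\alpha/4,\Delta^{1/4})$.

*Proposition 2.* Consider a sequence of designs and choices $(a,A,\mu)$ with $\operatorname{tr}A$ bounded and $\Delta\to0$. Suppose the $\varepsilon_g$ are independent with mean zero and $E\|\varepsilon_g\|^4\le K$ for a constant $K$.

(a) $L=z(\alpha)\{\operatorname{tr}(A\Sigma)\}^{1/2}+o_P(1)$.

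(b) If $\operatorname{tr}A\to1$, then $L=z(\alpha)(u^\top\Sigma u)^{1/2}+o_P(1)$.

(c) If $\Sigma\succeq I/K$, then the simpler interval $\widehat\theta\pm z(\alpha)(r^\top Ar)_+^{1/2}$ has asymptotic coverage at least $1-\alpha$, and it has the length in (a).

This proposition does not use Assumption 1.

## 5. The Price of Robustness

### 5.1 The shortest valid interval

The dual program gives a lower bound for every interval, whether or not it is linear, invariant or randomized. Write $\Pr_{\beta,I}$ for probability under coefficient $\beta$ and errors $N(0,I)$.

*Proposition 3.* Fix $t>0$, $\eta\in(0,1)$ and $\alpha<\alpha'<1$. Suppose an interval $J$ has coverage $1-\alpha$ for every $\beta$ and all centered Normal errors with block-diagonal covariance whose eigenvalues lie in $[\eta,(1+t)/\min_gq_g]$. Then
$$\sup_\beta\Pr_{\beta,I}\Big[\,|J|>2z(\alpha')\{(1-\eta)V(t)\}^{1/2}\Big]\ge\exp\Big\{-\frac{\alpha'}{\alpha'-\alpha}\Big(\frac{t^2}{2\eta}+\log2\Big)\Big\}.$$

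For a sequence of designs, define
$$V^*=\lim_{t\to\infty}\limsup_{n\to\infty}V_n(t)\in[1,\infty].$$

*Theorem 2.* Suppose the cluster sizes are bounded and the leverages are bounded away from one.

(a) Suppose $V^*<\infty$. Take $\mu=0$, and let $(a,A)$ solve (1) with $t=t_n\to\infty$ slowly enough. Then the interval of Theorem 1 has length at most $2z(\alpha)\sigma\sqrt{V^*}+o_P(1)$ under i.i.d. centered errors with variance $\sigma^2$ and finite fourth moment.

(b) Suppose that, for every $K$, intervals $J_n$ have asymptotic coverage at least $1-\alpha$, uniformly over $\beta$ and over centered Normal errors with block-diagonal covariance whose eigenvalues lie in $[1/K,K]$. If $\sup_\beta\Pr_{\beta,I}(|J_n|>\ell)\to0$ for a constant $\ell$, then $\ell\ge2z(\alpha)\sqrt{V^*}$.

The price of robustness is therefore exactly the factor $\sqrt{V^*}$. Finite-sample validity under all of Assumption 1 adds nothing to the first-order price of asymptotic validity under Normal errors.

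### 5.2 When robustness is free

*Corollary 1.* In the setting of Theorem 2, $V^*=1$ if and only if $V_n(1)\to1$. In that case the solution of (1) with $t=1$ gives an interval of length $2z(\alpha)(u^\top\Sigma u)^{1/2}+o_P(1)$ for all errors as in Proposition 2. The condition holds, in particular, if $\max_g\|u_g\|\to0$ and the leverages are at most $1/2-\kappa$ for some $\kappa>0$.

The last case corresponds to the regime of Cattaneo et al. (2018). There we obtain the length based on the true variance of least squares, now with finite-sample coverage.

Robustness is not always free. Take clusters of size one and $k$ pairs of units with
$$Y_{j1}=x_1\beta_j+\varepsilon_{j1},\qquad Y_{j2}=x_2\beta_j+\varepsilon_{j2},\qquad \theta=k^{-1/2}\sum_j\beta_j,$$
where $x_1,x_2>0$ and $x_1^2+x_2^2=1$. In each pair, $Q$ projects onto $(x_2,-x_1)$.

The weights $a=k^{-1/2}(1/(2x_1),1/(2x_2))$ in each pair and the matrix $A=Q/(4kx_1^2x_2^2)$ form a conservative pair with $\|A\|_F\to0$. The covariance $S=\operatorname{diag}(1/(2x_2^2),1/(2x_1^2))$ in each pair satisfies $QSQ=Q$. Both $\operatorname{tr}A$ and $\operatorname{gls}(S)$ equal $1/(4x_1^2x_2^2)$, so this is the value of $V^*$.

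With $x_1^2=1/5$, the shortest interval is $1.25$ times the benchmark and is not centered at least squares. The jackknife interval is $(x_1^2/x_2^2+x_2^2/x_1^2)^{1/2}\approx2.06$ times the benchmark.

### 5.3 Gaussian designs

Our last result allows every leverage to tend to one. Coverage is understood conditionally on $X$.

*Theorem 3.* Let the clusters have size one. Let the rows of $X$ be i.i.d. centered Normal vectors with nonsingular covariance, independent of the errors.

(a) If $d/(\sqrt n\log^{3/2}n)\to\infty$, there is an explicit choice of $(a,A,\mu)$ with $\operatorname{tr}A\to1$ and $\Delta\to0$ in probability. The interval of Theorem 1 then has length $2z(\alpha)(u^\top\Sigma u)^{1/2}+o_P(1)$ for all errors as in Proposition 2.

(b) If $1\le d=O(\sqrt n)$, there is a $\delta>0$ such that, for all large $n$ and with probability at least $1/2$ over $X$, every interval $J$ with coverage $1-\alpha$ for all independent centered Normal errors satisfies
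$$\sup_\beta\Pr_{\beta,I}\{|J|>2(1+\delta)z(\alpha)\}\ge\delta.$$

Dobriban and Su (2018) find the same order $\sqrt n$ as the point at which unbiased estimates of all $n$ variances come into existence for generic designs. Theorem 3 shows that it also governs efficient inference by any method.

## 6. Discussion

We have shown that heteroskedasticity and small clusters permit intervals that are both valid in finite samples and asymptotically shortest, even when the covariates use up most of the degrees of freedom.

Several ingredients have precedents. Dufour (2006) develops maximized Monte Carlo tests for general nuisance parameters. Harshaw, Middleton and Sävje (2021) choose conservative variance bounds by convex optimization in design-based inference. Matching an estimator to a hardest indistinguishable alternative by duality follows Donoho (1994). Our contributions are the confidence set for the magnitudes, the joint choice of weights and variance estimate in (1), and the matching lower bound.

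The main limitation is practical. The constants in $L$ are very conservative, so the closed-form interval will be far too wide at realistic sample sizes, and we report no simulations. The interval in Proposition 2(c) has the same limiting length and no such constants, but only an asymptotic guarantee.

Our optimality results also have a definite scope. They concern length at homoskedastic Normal errors, uniformly in $\beta$, so they do not conflict with methods that exploit a bounded regression function. Theorem 1 allows clusters of any size, but Theorem 2 does not, and Theorem 3 leaves a gap of $\log^{3/2}n$. Sharper constants and a theory for growing clusters are the natural next steps.

---

# Supplementary Materials

Section A.1 proves Proposition 1 and Lemma 1. Section A.2 establishes finite-sample validity, and Section A.3 computes the length. Section A.4 proves the lower bound and the optimality results. Section A.5 treats Gaussian designs.

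## A.1 The Error Model and the Dual Program

**Proof of Proposition 1.** Fix $\beta$ and $b>0$. Raise the mean of the first pair by $b$, which changes the target to $\theta+c_1b$; we may assume $c_1>0$. Give the two units of this pair independent errors with law $\frac12N(-b,1)+\frac12N(b,1)$, and keep the other errors standard Normal.

With probability $1/4$, both errors come from the first component, and then $Y$ has the law $\Pr_{\beta,I}$. Coverage therefore requires $\Pr_{\beta,I}(\theta+c_1b\notin J)\le4\alpha$. Letting $b\to\infty$, Fatou's lemma gives $\Pr_{\beta,I}(\sup J<\infty)\le4\alpha$. $\Box$

**Proof of Lemma 1.** The feasible set is closed and convex. On it the objective is at least $\|a\|^2+t\|A\|_F$, so the minimum is attained.

The pair $(u,\lambda Q)$ satisfies the matrix inequalities strictly for large $\lambda$, because $Q_{gg}\succ0$. By Slater's condition, strong duality holds and the dual optimum is attained (Boyd and Vandenberghe, 2004, Section 5.9). With multipliers $S_g\succeq0$, the Lagrangian is
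$$a^\top Sa+t\|A\|_F-\operatorname{tr}\{A\,Q(S-I)Q\}.$$
Its infimum over $X^\top a=c$ and symmetric $A=QAQ$ is $\operatorname{gls}(S)$ if $\|Q(S-I)Q\|_F\le t$, and is $-\infty$ otherwise. This proves (2).

A feasible $S$ satisfies $QSQ\preceq(1+t)Q$. Hence $Q_{gg}S_gQ_{gg}\preceq(QSQ)_{gg}\preceq(1+t)Q_{gg}$, and so $S_g\preceq(1+t)Q_{gg}^{-1}$. $\Box$

## A.2 Finite-Sample Validity

We use three standard facts. Products and linear images of log-concave laws are log-concave. A symmetric log-concave real variable with variance $v>0$ has density at most $(2v)^{-1/2}$ (Hensley, 1980). Its fourth moment is at most $6v^2$ (Barlow, Marshall and Proschan, 1963).

*Lemma A.1.* Let $N_l\ge0$ be finitely many random variables, and let $n_l\ge0$ be constants with $\Pr(N_l<n_l)\le\pi$ for each $l$. Then $\Pr(\sum_lN_l<\frac12\sum_ln_l)\le2\pi$.

**Proof.** On the event in question, $\sum_ln_l1\{N_l<n_l\}>\frac12\sum_ln_l$. The left side has mean at most $\pi\sum_ln_l$, so Markov's inequality applies. $\Box$

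*Lemma A.2.* Under Assumption 1, $\Pr(m\in\mathcal C)\ge1-\gamma$.

**Proof.** Condition on the latent variable throughout. Let $\Sigma_g$ be the covariance of $\varepsilon_g$, and put
$$s_g^2=\operatorname{tr}\Sigma_g,\qquad F=\sum_{g,h}\|A_{gh}\|_F^2\,s_g^2s_h^2.$$

*Step 1: the residuals bound $F$.* Let $v_g=E\|r_g\|^2$. Independence of the clusters gives
$$v_g\ge\operatorname{tr}(Q_{gg}\Sigma_gQ_{gg})\ge q_g^2s_g^2,\qquad E\|r\|^2=\sum_g\operatorname{tr}(Q_{gg}\Sigma_g)\ge\sum_gq_gs_g^2.$$
Write $\|A_{gh}\|_F^2\le\mu^2q_gq_h+(\|A_{gh}\|_F^2-\mu^2q_gq_h)_+$, and use $2s_g^2s_h^2\le s_g^4+s_h^4$ on the second part. This yields
$$F\le\mu^2\Big(\sum_gq_gs_g^2\Big)^2+\sum_gw_gs_g^4\le\mu^2(E\|r\|^2)^2+\sum_g\frac{w_gv_g^2}{q_g^4}.\tag{A.1}$$

Let $\nu=\gamma/17$. Each residual $r_i$ is symmetric and log-concave, so $\Pr(r_i^2<\nu^2Er_i^2)\le\sqrt2\,\nu$. By Lemma A.1, for any set $B$ of units,
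$$\Pr\big(\|r_B\|^2<\tfrac12\nu^2E\|r_B\|^2\big)\le2\sqrt2\,\nu.\tag{A.2}$$
Applying (A.2) to each cluster and using Lemma A.1 again gives
$$\Pr\Big(\sum_g\frac{w_g\|r_g\|^4}{q_g^4}<\frac{\nu^4}8\sum_g\frac{w_gv_g^2}{q_g^4}\Big)\le4\sqrt2\,\nu.$$
Combine this with (A.1) and with (A.2) for the set of all units. Outside an event of probability $6\sqrt2\,\nu\le\gamma/2$, we have $F\le8\nu^{-4}T^2$. Since $192\cdot17^4<4100^2$, this implies
$$24F/\gamma\le M^2.\tag{A.3}$$

*Step 2: the second moment.* Because $A_{gg}\succeq a_ga_g^\top$,
$$\sum_gm_g^2\le\sum_g\varepsilon_g^\top A_{gg}\varepsilon_g=r^\top Ar-D,\qquad D=\sum_{g\ne h}\varepsilon_g^\top A_{gh}\varepsilon_h.$$
Terms of $D$ from distinct unordered pairs of clusters are centered and uncorrelated. Thus
$$ED^2=2\sum_{g\ne h}E(\varepsilon_g^\top A_{gh}\varepsilon_h)^2\le2F.$$
By Chebyshev's inequality, $|D|\le(8F/\gamma)^{1/2}$ with probability at least $1-\gamma/4$.

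*Step 3: the fourth moment.* Since $\|a_g\|^2\le\|A_{gg}\|_F$,
$$E\sum_gm_g^4\le6\sum_g(a_g^\top\Sigma_ga_g)^2\le6\sum_g\|A_{gg}\|_F^2s_g^4\le6F.$$
By Markov's inequality, $\sum_gm_g^4\le24F/\gamma$ with probability at least $1-\gamma/4$.

When (A.3) and the bounds of Steps 2 and 3 all hold, $m\in\mathcal C$. $\Box$

**Proof of Theorem 1.** The first claim is Lemma A.2. Given $m$, the value $p(\theta;m)$ is a valid $p$-value. Hence, as in Berger and Boos (1994),
$$\Pr\{p_\gamma(\theta)\le\alpha\}\le\Pr(m\notin\mathcal C)+\Pr\{p(\theta;m)\le\alpha-\gamma\}\le\alpha.$$

It remains to show that $p(\theta_0;m')\le\alpha-\gamma$ whenever $m'\in\mathcal C$ and $|\widehat\theta-\theta_0|>L$. If $M=0$, then $m'=0$ and this $p$-value is zero. Otherwise put $x_0=z(\alpha-2\gamma)\widehat V^{1/2}$ and $b=5\gamma^{-1/4}M^{1/2}$, so that $L=x_0+b$.

Let $f$ be the indicator of $\{|x|\ge x_0+b/2\}$, convolved four times with the uniform density on $[-b/8,b/8]$. Then
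$$1\{|x|\ge L\}\le f(x)\le1\{|x|>x_0\}.$$
Its fourth derivative is $(b/4)^{-4}$ times a fourth difference of an indicator, so it is at most $2048/b^4$ in absolute value.

Replace the signs $\xi_g$ one at a time by independent standard Normal variables $Z_g$. The first three moments agree, and the fourth moments are $1$ and $3$. Taylor's theorem gives
$$\Big|Ef\Big(\sum_g\xi_gm_g'\Big)-Ef\Big(\sum_gZ_gm_g'\Big)\Big|\le\frac{2048}{b^4}\cdot\frac{1+3}{24}\,M^2\le\gamma.$$
The Normal sum has variance at most $\widehat V$, so its expectation of $f$ is at most $\alpha-2\gamma$. Therefore $p(\theta_0;m')\le\alpha-\gamma$. $\Box$

## A.3 The Length of the Interval

**Proof of Proposition 2.** Each residual is a sum of independent centered cluster terms, and $\sum_jQ_{ij}^2=Q_{ii}$. Expanding the fourth power gives $Er_i^4\le3KQ_{ii}^2$. By Minkowski's inequality,
$$E\|r_g\|^4\le3K(\operatorname{tr}Q_{gg})^2,\qquad E\|r\|^4\le3Kd^2.$$
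Hence $ET^2\le3K\Delta^2$. Since $\gamma=\Delta^{1/4}$ eventually, $M=O_P(\Delta^{3/8})$ and $\gamma^{-1/4}M^{1/2}=O_P(\Delta^{1/8})$.

Next, $\sum_gq_g\le d$ and $\operatorname{tr}Q_{gg}\ge q_g^2$, so
$$\|A\|_F^2\le\mu^2d^2+\sum_gw_g\le\Delta^2.$$
It follows that $\operatorname{var}(\varepsilon^\top A\varepsilon)\le2K\|A\|_F^2\to0$, and thus $r^\top Ar=\operatorname{tr}(A\Sigma)+o_P(1)$. Because $A_{gg}\succeq0$ and $\Sigma\preceq\sqrt K\,I$, we have $0\le\operatorname{tr}(A\Sigma)\le\sqrt K\operatorname{tr}A$, which is bounded. This proves (a).

For (b), the constraints $A_{gg}\succeq a_ga_g^\top$ give
$$0\le\operatorname{tr}(A\Sigma)-a^\top\Sigma a\le\sqrt K(\operatorname{tr}A-\|a\|^2)\to0.$$
Also $\|a-u\|^2\le\operatorname{tr}A-1\to0$, so $a^\top\Sigma a-u^\top\Sigma u\to0$.

For (c), note that $a^\top\Sigma a\ge1/K$ and $\sum_gE(a_g^\top\varepsilon_g)^4\le K\|A\|_F^2\to0$. By Lyapunov's theorem, $(\widehat\theta-\theta)/(a^\top\Sigma a)^{1/2}$ is asymptotically standard Normal. Since $r^\top Ar\ge a^\top\Sigma a+o_P(1)$, the coverage claim follows. The length follows from $r^\top Ar=\operatorname{tr}(A\Sigma)+o_P(1)$. $\Box$

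## A.4 Optimality

**Proof of Proposition 3.** Let $S$ attain (2), and put $S'=(1-\eta)S+\eta I$. By Lemma 1, $J$ has coverage $1-\alpha$ under errors $N(0,S')$. Draw $\beta\sim N(0,\tau^2I)$. Let $P_1$ and $P_0$ be the marginal laws of $Y$ under error covariances $S'$ and $I$. Any auxiliary randomization is treated as part of the data.

*Step 1: $J$ is often long under $P_1$.* The posterior law of $\theta$ is Normal with variance $c^\top(X^\top S'^{-1}X+\tau^{-2}I)^{-1}c$. As $\tau\to\infty$, this tends to $\operatorname{gls}(S')\ge(1-\eta)V(t)+\eta$. So for large $\tau$ the posterior variance exceeds $(1-\eta)V(t)$.

Let $\mathcal E$ be the event in the proposition. Outside $\mathcal E$, the interval has posterior probability at most $1-\alpha'$. Coverage therefore requires $1-\alpha\le1-\alpha'+\alpha'P_1(\mathcal E)$, that is,
$$P_1(\mathcal E)\ge(\alpha'-\alpha)/\alpha'.$$

*Step 2: $P_1$ is close to $P_0$.* Let $\Gamma=I+\tau^2XX^\top$ and $E_\tau=\Gamma^{-1/2}(S'-I)\Gamma^{-1/2}$. As $\tau\to\infty$, $\Gamma^{-1/2}\to Q$, so $\|E_\tau\|_F\le t$ for large $\tau$. Also $I+E_\tau\succeq\eta I$, because $S'+\tau^2XX^\top\succeq\eta\Gamma$. If $e_l$ are the eigenvalues of $E_\tau$, then
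$$\mathrm{KL}(P_1\|P_0)=\frac12\sum_l\{e_l-\log(1+e_l)\}\le\frac12\sum_l\frac{e_l^2}{1+e_l}\le\frac{t^2}{2\eta}.$$

The data-processing inequality gives $\mathrm{KL}(P_1\|P_0)\ge P_1(\mathcal E)\log\{1/P_0(\mathcal E)\}-\log2$. Combining the two steps bounds $P_0(\mathcal E)$ from below as claimed. Finally, $P_0(\mathcal E)\le\sup_\beta\Pr_{\beta,I}(\mathcal E)$. $\Box$

**Proof of Theorem 2.** If cluster sizes are at most $\bar n$, all $q_g\ge\kappa$, and $\mu=0$, then
$$\Delta\le\bar n\,\kappa^{-2}\|A\|_F.\tag{A.4}$$

(a) Each $V_n(t)$ is nondecreasing in $t$, so $\limsup_nV_n(t)\le V^*$ for every $t$. A diagonal argument gives $t_n\to\infty$ with $V_n(t_n)\le V^*+o(1)$, and the same holds for any slower sequence. The solutions of (1) then satisfy $\operatorname{tr}A\le V^*+o(1)$ and $\|A\|_F\le V_n(t_n)/t_n\to0$. Apply (A.4) and Proposition 2(a) with $\Sigma=\sigma^2I$.

(b) Fix $t$, $\eta$ and $\alpha<\alpha_1<\alpha'<1$. For large $n$, Proposition 3 applies to $J_n$ with $\alpha_1$ in place of $\alpha$. Its lower bound is positive and does not depend on $n$. Since $\sup_\beta\Pr_{\beta,I}(|J_n|>\ell)\to0$, we must have
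$$\ell\ge2z(\alpha')\{(1-\eta)V_n(t)\}^{1/2}$$
for all large $n$. Take the upper limit in $n$, and then let $t\to\infty$, $\eta\to0$ and $\alpha'\downarrow\alpha$. $\Box$

**Proof of Corollary 1.** For the solution of (1) at $t=1$,
$$V_n(1)-1=(\operatorname{tr}A-1)+\|A\|_F,$$
and both terms on the right are nonnegative. Using the same pair for $t\ge1$ gives $V_n(1)-1\le V_n(t)-1\le t\{V_n(1)-1\}$. This proves the equivalence. If $V_n(1)\to1$, then $\operatorname{tr}A\to1$ and $\|A\|_F\to0$, so (A.4) and Proposition 2(b) give the length.

For the last claim, let $S$ be feasible in (2) with $t=1$, and put $W=S-I$. Then
$$\|W\|_F^2=\|QWQ\|_F^2+\|QWH\|_F^2+\|HW\|_F^2\le1+2\|HW\|_F^2.$$
Since $W$ is block diagonal,
$$\|HW\|_F^2=\sum_g\operatorname{tr}(H_{gg}W_g^2)\le(1/2-\kappa)\|W\|_F^2.$$
Hence $\|W\|_F^2\le1/(2\kappa)$. By the Cauchy–Schwarz inequality and $\sum_g\|u_g\|^2=1$,
$$\operatorname{gls}(S)\le u^\top Su\le1+\|W\|_F\Big(\sum_g\|u_g\|^4\Big)^{1/2}\le1+(2\kappa)^{-1/2}\max_g\|u_g\|.\qquad\Box$$

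## A.5 Gaussian Designs

For an orthogonal matrix $O$, the design $OX$ has the same law as $X$, and it replaces $(u,Q)$ by $(Ou,OQO^\top)$. Hence $Q$ is a uniformly distributed projection of rank $d$. We may also write
$$u=H\zeta/\|H\zeta\|,\qquad\zeta\sim N(0,I_n)\text{ independent of }Q.$$
In particular, $u$ is uniform on the unit sphere and $Q_{ii}\sim\mathrm{Beta}(d/2,p/2)$. Given $Q_{ii}$, the vector $(Q_{ij})_{j\ne i}$ is uniform on a sphere of squared radius $Q_{ii}(1-Q_{ii})$. Below, $C$ denotes a constant that may change from line to line.

**Proof of Theorem 3(a).** By passing to subsequences, we may treat two cases separately.

If $p\le n/4$, then with probability tending to one all leverages are at most $1/3$, and $\max_i|u_i|\to0$ in probability. The proof of Corollary 1 shows that the solution of (1) with $t=1$, together with $\mu=0$, has the required properties.

Now let $p>n/4$, and put $\rho=\sqrt n\log^{3/2}n/d\to0$. Chi-squared and spherical tail bounds show that, with probability tending to one and uniformly over $i\ne j$,
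$$Q_{ii}=\frac dn\{1+o(1)\},\qquad H_{ii}=\frac pn\{1+o(1)\},\qquad Q_{ij}^2\le\frac{Cd\log n}{n^2}.\tag{A.5}$$
Take $a=u$, and define
$$e_j=u_j^2-\frac{H_{jj}}p,\qquad B=Q\operatorname{diag}\Big(\frac{e_j}{Q_{jj}^2}\Big)Q,\qquad\lambda=\max_i\frac{u_i^2-B_{ii}}{Q_{ii}},$$
$$A=B+\lambda Q,\qquad\mu=\max_{i\ne k}\frac{|A_{ik}|}{(Q_{ii}Q_{kk})^{1/2}}.$$
The choice of $\lambda$ makes $(u,A)$ a conservative pair.

*Step 1: linear combinations of the $e_j$.* Let $f\in\mathbb R^n$ depend only on $Q$, and put $G=H\operatorname{diag}(f)H$. Then
$$\|H\zeta\|^2\sum_jf_je_j=\zeta^\top\Big(G-\frac{\operatorname{tr}G}pH\Big)\zeta.$$
The matrix on the right has trace zero and Frobenius norm at most $\|f\|$. For a symmetric matrix $G'$ with trace zero and $x\ge1$, we have $\Pr(|\zeta^\top G'\zeta|>4x\|G'\|_F)\le2e^{-x}$ (Boucheron, Lugosi and Massart, 2013, Example 2.12).

Take $x=3\log n$, and note that $\|H\zeta\|^2\ge p/2$ with probability tending to one. For any $n^2$ such vectors $f$, with probability tending to one, we then have simultaneously
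$$\Big|\sum_jf_je_j\Big|\le\frac{C\|f\|\log n}n.\tag{A.6}$$

*Step 2: the entries of $B$.* For $i\ne k$, $B_{ik}=\sum_jf_je_j$ with $f_j=Q_{ij}Q_{jk}/Q_{jj}^2$. The difference $B_{ii}-e_i$ has the same form with $k=i$ and the term $j=i$ omitted. In both cases, (A.5) and $\sum_jQ_{ij}^2=Q_{ii}$ give
$$\|f\|^2\le C\Big(\frac nd\Big)^4\max_{j\ne l}Q_{jl}^2\,\max_jQ_{jj}\le\frac{Cn\log n}{d^2}.$$
By (A.6), $|B_{ik}|\le C\rho/n$ and $|B_{ii}-e_i|\le C\rho/n$, uniformly in $i\ne k$.

*Step 3: the entries of $A$.* Uniformly in $i$,
$$u_i^2-B_{ii}=H_{ii}/p+O(\rho/n)=\{1+o(1)\}/n.$$
Hence $\lambda=\{1+o(1)\}/d$ and $A_{ii}=u_i^2+o(1/n)$, so $\operatorname{tr}A\to1$. For $i\ne k$,
$$|A_{ik}|\le\frac Cn\big\{\rho+(\log n/d)^{1/2}\big\}=o(1/n),$$
so $\mu d\to0$. By the choice of $\mu$, $w_i\le A_{ii}^2$. Since $E\sum_iu_i^4=3/(n+2)$,
$$\sum_i\frac{w_i}{Q_{ii}^2}\le C\Big(\frac nd\Big)^2\Big(\sum_iu_i^4+\frac1n\Big)=O_P\Big(\frac n{d^2}\Big).$$
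Thus $\Delta\to0$ in probability. Proposition 2(b), applied conditionally on $X$ along almost surely convergent subsequences, gives the length. $\Box$

**Proof of Theorem 3(b).** Let $h_i=1$ if $\zeta_i^2$ exceeds the median of $\chi_1^2$, and let $h_i=-1$ otherwise. Put $W=\operatorname{diag}(h)$ and $c_0=E(h_1\zeta_1^2)\in(0,1)$. The $h_i$ are independent fair signs and are independent of $Q$, so
$$E\|QWQ\|_F^2=\sum_iEQ_{ii}^2=\frac{d(d+2)}{n+2}=O(1).$$
Also $\|\zeta-H\zeta\|^2\sim\chi_d^2$ is $o_P(n)$. Hence $\|u-\zeta/\sqrt n\|\to0$ and $u^\top Wu\to c_0$ in probability.

Let $S=I+bW$ with $b=c_0/4$, so that $S\succeq I/2$. Any $a$ with $X^\top a=c$ equals $u+y$ with $y\perp u$. Therefore
$$a^\top Sa\ge1+b\,u^\top Wu-2b\|y\|+\tfrac12\|y\|^2\ge1+b\,u^\top Wu-2b^2.$$
It follows that $\operatorname{gls}(S)\ge1+c_0^2/8-o_P(1)$.

By Markov's inequality and (2), there is a fixed $t$ such that $V(t)\ge1+c_0^2/9$ with probability at least $1/2$ for all large $n$. Choose $\alpha'>\alpha$ and $\eta>0$ so that
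$$z(\alpha')^2(1-\eta)(1+c_0^2/9)>z(\alpha)^2.$$
Proposition 3 then gives the claim for a sufficiently small $\delta>0$. $\Box$
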